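\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsfonts}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\E{\mathbb E}
\def\K{\mathbb K}
\def\A{\mathcal A}
\def\cO{\mathcal O}
\def\p{\mathfrak p}
\def\m{\mathfrak m}
\def\kk{\mathbf k}
\def\eps{\varepsilon}
\def\sR{{}^*\R}
\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\ord}{ord}
\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\title{On the o-minimality of Dulac maps and the cyclicity of hyperbolic polycycles in any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\noindent 2020 MSC numbers: 34C07, 37G15, 37C29, 03C64
\begin{abstract}
We prove that the flow of an analytic family of vector fields near a hyperbolic singular point, taken for all times and as a function of the parameters, is definable in an o-minimal structure if and only if the eigenvalues are real. Hence, in any dimension, a hyperbolic polycycle with any number of vertices generates a uniformly bounded number of isolated periodic orbits of bounded length, under every analytic deformation with real eigenvalues.
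\end{abstract}

\section{Introduction}
Let
\begin{equation}\label{family}
\dot x=v_\lambda(x),\qquad x\in\R^n,\quad\lambda\in(\R^q,0)
\end{equation}
be an analytic family of analytic vector fields. A hyperbolic polycycle of $v_0$ is a compact connected set made of finitely many hyperbolic singular points and of orbits which join them. We ask how many isolated periodic orbits are born from such a set, and how their number depends on $\lambda$. For $n=2$ the boundedness of this number is a case of Roussarie's finite cyclicity conjecture \cite{rous}. It was proved by Roussarie for one saddle and by Gavrilov \cite{gavr} for two.

An o-minimal structure is a class of subsets of the spaces $\R^m$, called definable. It contains the semialgebraic sets, it is closed under Boolean operations, products and projections, and its members in $\R$ are finite unions of points and intervals. Definable sets split into finitely many cells, and the fibers of a definable family have a bounded number of connected components \cite{dries}.

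\emph{Our aim is to show that the flow of (\ref{family}) near a hyperbolic singular point, as a function of the initial point, of $\lambda$ and of the unbounded time, is definable in an o-minimal structure exactly when the eigenvalues are real} (Theorem \ref{flow}). \emph{We deduce that, for every $n$, a hyperbolic polycycle with real eigenvalues produces a uniformly bounded number of isolated periodic orbits of any given bounded length} (Theorem \ref{cyc}). The eigenvalues may vary with $\lambda$. Nothing is assumed about resonances, the number of vertices, the return map or the genericity of the family.

In the plane the finiteness statement alone is not new. Mourtada's preprint \cite{mour} asserts it for all hyperbolic polycycles, and asks whether the algebras used there generate an o-minimal structure. A recent preprint of OpenAI \cite{oai} asserts a uniform bound for all planar polynomial fields of a given degree, whatever their singular points. The main theorems of both works are planar counting statements.

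The closest result to Theorem \ref{flow} is that of Kaiser, Rolin and Speissegger \cite{krs}. It concerns non-resonant planar saddles, and deformations which keep the linear parts fixed. Speissegger \cite{spei} conjectures o-minimality for all parametric transition maps, and singles out the hyperbolic ones as the next case. Theorem \ref{flow} settles that case. In higher dimension, Arnold, Ilyashenko and Yakovenko conjectured finiteness for orbits making a bounded number of turns near a polycycle of finite codimension with real eigenvalues, saddle-nodes being allowed. This is known under additional nondegeneracy assumptions on the singular points, see \cite{kalo}. For analytic families with hyperbolic vertices, Theorem \ref{cyc} needs neither these assumptions nor finite codimension. Non-hyperbolic singular points are not treated here.

Like \cite{gavr}, we work in a complex domain, but we do not count zeros there. We show that a sequence of solutions of a system involving Dulac maps can be joined, inside the solution set, to a single curve. The curve is built one scale at a time. At each scale the Phragm\'en--Lindel\"of principle turns a formal solution into a true one, as in Ilyashenko's work on one polycycle \cite{ilya}. The plan of following an escaping sequence of solutions through its hierarchy of scales is also that of \cite{oai}. No result of \cite{mour} or \cite{oai} is used.

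Section \ref{dulac} describes the Dulac map in a complex domain, and Section \ref{one} collects facts about expansions in one variable. The main technical result, Proposition \ref{isolated}, is proved in Section \ref{iso}. We deduce o-minimality in Section \ref{omin} and finite cyclicity in Section \ref{cycsec}.

\section{The Dulac map}\label{dulac}
The letter $C$ stands for constants which do not depend on the small number $\eps$.

\subsection{Dulac functions}
Let $e[u_0,\dots,u_k]$ be the divided difference of the exponential. It is a symmetric entire function, bounded by $\max|e^{u_j}|$, whose partial derivatives are again divided differences, and
\begin{equation}\label{dd}
e[u_0,\dots,u_k]=e^{u_0}e[0,u_1-u_0,\dots,u_k-u_0]
=\frac{e[u_1,\dots,u_k]-e[u_0,\dots,u_{k-1}]}{u_k-u_0}.
\end{equation}
For a matrix $M$ with eigenvalues $\mu_0,\dots,\mu_d$, polynomial interpolation gives
\begin{equation}\label{interp}
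e^{TM}=\sum_{k=0}^dT^k\,e[\mu_0T,\dots,\mu_kT]\prod_{j<k}(M-\mu_j).
\end{equation}
Call a function of $(T,p)$ \emph{elementary at} $p^0\in\R^m$ if it is a polynomial in $T$ and in expressions $e[\mu_0(p)T,\dots,\mu_k(p)T]$, where the $\mu_j$ are real affine functions and the coefficients are real analytic near $p^0$. Put
$$
\mathbf D_\eps(p^0)=\{(T,p)\in\C\times\C^m:\ |p-p^0|<\eps,\ \ \eps^{-1}<|T|<e^{\eps\Re T},\ \ |T|\,|\Im p|<\eps\Re T\}.
$$
\begin{definition}
Let $P\subset\R^m$ be open. A real analytic function $G$ on $(T_0,\infty)\times P$ is a \emph{Dulac function} if for all $p^0\in P$ and $N>0$ there are $\eps>0$ and a function $G_N$, elementary at $p^0$, such that $G$ extends holomorphically to $\mathbf D_\eps(p^0)$ and satisfies there $|G-G_N|\le e^{-N\Re T}$.
\end{definition}
Examples are $e^T$ and the analytic functions of $p$. A Dulac function is $O(e^{C\Re T})$ on $\mathbf D_\eps$. A displacement of size $1/|T|$ keeps a point of $\mathbf D_{\eps/2}$ inside $\mathbf D_\eps$. Hence, by Cauchy's estimates, derivatives of Dulac functions are Dulac functions.

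\subsection{Analytic continuation}
Consider a real analytic family $v$, with flow $\phi^s$, of the form
\begin{equation}\label{saddle}
\dot x=A(x,y,p)x,\quad \dot y=B(x,y,p)y,\qquad x\in\R^{n_1},\ y\in\R^{n_2},\ p\in P.
\end{equation}
Assume that $A,B$ are bounded and holomorphic for $|x|,|y|<3$ and $p$ in a complex neighborhood of $P$, and that on this set
\begin{equation}\label{diss}
\Re\langle Aw,w\rangle\le-2\kappa|w|^2,\qquad \Re\langle Bw,w\rangle\ge2\kappa|w|^2,\qquad\kappa>0.
\end{equation}
Assume also that the eigenvalues of $A_0=A(0,0,p)$ and $B_0=B(0,0,p)$ are among the coordinates of $p$. Following Shilnikov \cite{sh67}, we prescribe $x(0)=\xi$ and $y(T)=\eta$, and define the Dulac map by
$$\mathcal D(T,p,\xi,\eta)=(x(T),y(0)).$$
Put $R=\Re T$, and let $l_T$ be the broken line with vertices $0$, $R/2$, $R/2+i\Im T$, $T$.

\begin{lemma}\label{cont}
Let $|\xi|,|\eta|<1$. Suppose that $T>0$, or that $(T,p)\in\mathbf D_\eps(p^0)$ with $\eps$ small. Then (\ref{saddle}) has exactly one solution along $l_T$ such that $x(0)=\xi$, $y(T)=\eta$ and
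\begin{equation}\label{weights}
|x(s)|\le e^{-\kappa\Re s},\qquad |y(s)|\le e^{-\kappa(R-\Re s)}.
\end{equation}
The map $\mathcal D$ is holomorphic, and real for real data.
\end{lemma}
{\bf Proof.}
Give the continuous maps $(x,y)$ on $l_T$ the norm whose closed unit ball is (\ref{weights}). To a map of norm less than $2$ associate the solution of the linear problem
$$\dot{\tilde x}=A(x,y,p)\tilde x,\quad\tilde x(0)=\xi,\qquad\dot{\tilde y}=B(x,y,p)\tilde y,\quad\tilde y(T)=\eta.$$
On the horizontal segments $|\tilde x|$ decreases at the rate $2\kappa$ at least. The vertical segment, if there is one, has length less than $e^{\eps R}$, and $A-A_0=O(e^{-\kappa R/2})$ on it. By (\ref{interp}), $\|e^{i\sigma A_0}\|\le e^{C\eps R}$ for real $|\sigma|\le|T|$. Gronwall's inequality then shows that $|\tilde x|$ grows on this segment by a factor at most $e^{C\eps R}$. The same holds for $\tilde y$ in reversed time. So $(\tilde x,\tilde y)$ satisfies (\ref{weights}).

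A holomorphic map of a ball of a Banach space into a smaller concentric ball has a unique fixed point, which is the limit of the iterates \cite{eh}. This gives existence, uniqueness, reality and holomorphy in $(p,\xi,\eta)$. The map $y(0)\mapsto y(T)$ has the holomorphic right inverse $\eta\mapsto y(0)$, so it is nondegenerate. The implicit function theorem therefore continues the solution holomorphically to nearby values of $T$. The continued solution has norm less than $2$, so it is the fixed point. $\Box$

\subsection{Asymptotic expansion}
\begin{lemma}\label{lin}
Fix $p^0\in P$ and $N\ge2$. For $p$ near $p^0$ there are a matrix $M(p)$ and a column $\Phi(x,y,p)$, holomorphic for $|x|,|y|<2$ and real for real data, such that:
\begin{itemize}
\item[(a)] $v\Phi=M\Phi+O(|x|^N|y|^N)$ for $|x|,|y|\le1$;
\item[(b)] the eigenvalues of $M(p)$ are real linear forms in $p$, whose values at $p^0$ are eigenvalues of $A_0(p^0)$;
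\item[(c)] $\Phi(0,y,p)=0$, and $\partial_x\Phi(0,y,p^0)$ is injective for $|y|<1$.
\end{itemize}
\end{lemma}
{\bf Proof.}
Let $L\ge N$ be large. The derivation $v$ acts on the jets of order $<2L$ at the origin, and its eigenvalues are linear forms in $p$. Take those forms whose values at $p^0$ are eigenvalues of $A_0(p^0)$. Let $\Phi_0$ be a basis of the corresponding spectral subspace, analytic in $p$ and represented by polynomials. The linear parts of its entries span the coordinates $x_i$, and
$$v\Phi_0=M\Phi_0+h_1+h_2,\qquad h_1=O(|x|^L),\quad h_2=O(|y|^L),$$
where $M$ satisfies (b).

Put $C_0=\sup\|A\|+\sup\|B\|+1$, so that $\|e^{\pm sM}\|=O(e^{C_0s})$ for $s\ge0$. If $|x|<2$ and $|y|<2e^{-C_0s}$, then $\phi^s(x,y)$ is defined and its first component has norm at most $|x|e^{-2\kappa s}$. Let $U_s$ be the Taylor polynomial in $y$, of degree $<N$, of $h_1\circ\phi^s$. By Cauchy's estimates $U_s=O(|x|^Le^{(NC_0-2\kappa L)s})$. Thus, if $2\kappa L>(N+1)C_0$, the integral
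$$\Psi_1=\int_0^\infty e^{-sM}U_s\,ds$$
converges and is $O(|x|^L)$. Since $\partial_sU_s=vU_s+O(|y|^N)$, integration by parts shows that $(v-M)\Psi_1+h_1$ vanishes to order $N$ on $\{y=0\}$. It also vanishes to order $L$ on $\{x=0\}$. Reversing time, we find in the same way $\Psi_2=O(|y|^L)$ which corrects $h_2$. Then $\Phi=\Phi_0+\Psi_1+\Psi_2$ satisfies (a) and has the same linear part as $\Phi_0$.

On $\{x=0\}$ we have $\Phi=e^{sM}\Phi\circ\phi^{-s}$. Letting $s\to\infty$ gives $\Phi=0$ there. On this set the matrix $Q=\partial_x\Phi$ satisfies $vQ=MQ-QA$, so its rank is constant along orbits. These orbits tend to the origin in negative time, and the rank at the origin is $n_1$. $\Box$

\begin{theorem}\label{isdulac}
The components of $\mathcal D$ are Dulac functions of $T$ and $(p,\xi,\eta)$.
\end{theorem}
{\bf Proof.}
Fix $(p^0,\xi^0,\eta^0)$ and $N$. Let $\Phi^*,M^*$ be given by Lemma \ref{lin} for $-v$, with $x$ and $y$ exchanged. Put $E=e^{TM}$ and $E^*=e^{TM^*}$. On $\mathbf D_\eps$, formula (\ref{interp}) gives $\|e^{sM}\|,\|e^{sM^*}\|\le e^{C\eps R-\kappa\Re s}$ for $\Re s\ge0$, $|s|\le|T|$. By (\ref{weights}), $|x||y|\le e^{-\kappa R}$ along $l_T$. Variation of constants along $l_T$ yields
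$$\Phi(x(T),\eta)=E\,\Phi(\xi,y(0))+r,\qquad\Phi^*(\xi,y(0))=E^*\Phi^*(x(T),\eta)+r^*,$$
where $r,r^*=O(e^{-\kappa NR/2})$. Moreover $x(T),y(0),E,E^*$ are $O(e^{-\kappa R/2})$.

Regard $E,E^*,r,r^*$ as independent variables. When they vanish, (c) allows us to keep $n_1$ equations of the first group and $n_2$ of the second, for which $x(T)=0$, $y(0)=0$ is a nondegenerate solution. Hence $\mathcal D$ is a real analytic function of $(E,E^*,r,r^*,p,\xi,\eta)$. Set $r=r^*=0$ and take the Taylor polynomial of degree $N$ in $(E,E^*)$. The result is elementary by (\ref{interp}), and the error is $O(e^{-\kappa NR/2})$. Since $N$ is arbitrary, the theorem follows. $\Box$

\section{Expansions in one variable}\label{one}
In an ordered field containing $\R$ we write $f\prec g$ if $n|f|<|g|$ for all integers $n$. An element is \emph{finite} if it is bounded by a real number. The \emph{type} of a finite list of elements consists of their signs and of the relations $\prec$ which hold between them.

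For a real closed field $\kk$, let $\kk((t))$ be the field of series $\sum h_\nu t^\nu$ with real exponents, finitely many of them lying below any given bound. It is real closed, ordered by the sign of the first coefficient, and complete for the valuation $\ord$ given by the first exponent.

We use \emph{Newton's method} in the following form. Let $g$ be a real or holomorphic map between spaces of equal dimension, and let $K\ge4$. Suppose that $\|d^2g\|\le K$ on the ball $|z-z_0|\le K^{-2}$, that $\|dg(z_0)^{-1}\|\le K$, and that $|g(z_0)|\le K^{-4}$. Then $z\mapsto z-dg(z_0)^{-1}g(z)$ is a contraction of the ball of radius $K^{-2}/2$. So $g$ has a single zero $z_*$ in this ball, and there
\begin{equation}\label{newton}
|z-z_*|\le2K|g(z)|.
\end{equation}

\subsection{Hardy fields in a half-plane}
By a Hardy field we mean a field of germs at $s=+\infty$ of real analytic functions, which contains $\R$ and is closed under differentiation. Its elements are eventually monotone. Any element $W\to+\infty$ can serve as the variable. We call $f$ \emph{$W$-regular} if it extends holomorphically to a half-plane $\Re W>R$ and has a limit in $\R\cup\{\infty\}$ as $\Re W\to+\infty$. This is then also its limit on the real axis.

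\begin{definition}
A \emph{test field} $(H,W,Y)$ is a real closed Hardy field $H$ with elements $W\to+\infty$ and $0<Y=O(W)$, such that every $f\in H$ is $W$-regular and satisfies $|f|\le e^{K\Re Y}$ on some half-plane, for some $K>0$.
\end{definition}
The algebraic germs, with $W=s$ and $Y=\sqrt s$, form a test field. In the next two lemmas $(H,W,Y)$ is a test field, $\zeta\in H$ is positive with $\zeta\succ W$, and
$$W^+=\zeta-\sqrt{\zeta W},\qquad t=e^{-\zeta}.$$

\begin{lemma}\label{angle}
Every $f\in H$ is $W^+$-regular. As $\Re W^+\to+\infty$ we have $\Re\zeta\ge\Re W^+$, and $\log|f|=o(\Re\zeta)$ if $f\ne0$.
\end{lemma}
{\bf Proof.}
Let $\delta=W^+\,d/dW^+$. Take a positive $Z\in H$ with $1\prec Z\prec W^+$, and put $\beta=\delta\log(W^+/Z)\in H$. On the real axis $0<\beta<1$ and $\int\beta\,d\log W^+=\infty$. Hence the limit of $\delta\beta/\beta$ is neither positive nor negative, so it is $0$. Also $Z\beta\to\infty$: this is clear if $\lim\beta>0$, and otherwise $\delta\log(Z\beta)\to1$.

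Choose $R$ such that, for $\Re W>R$, the functions $\delta W$, $Z^{\pm1}$, $\beta^{\pm1}$ are holomorphic and $|\delta\beta/\beta|<1/100$. Start from a large real value $W^+=\rho$, where $Z=Z_0$ and $\beta=\beta_0$. Continue $W$ along the arc $W^+=\rho e^{i\theta}$, $|\theta|\le\pi/2$, by solving $dW/d\theta=i\,\delta W$. As long as $\Re W>R$, we have $|\beta-\beta_0|<\beta_0/10$ and $d\log Z/d\theta=i(1-\beta)$. Therefore
$$|\arg Z|\le\tfrac\pi2(1-0.9\beta_0),\qquad Z_0/2\le|Z|\le2Z_0,\qquad\Re Z\ge Z_0\beta_0/3.$$
For $Z=W$ this shows that the continuation exists on the whole arc, and that $\Re W\to+\infty$ as $\rho\to\infty$. The first claim follows. For $Z=\sqrt{\zeta W}-KY$ it gives $\Re\zeta\ge\Re W^++K\Re Y$ for large $\rho$, whatever $K\ge0$. The other claims follow, because $\log|f|=O(\Re Y)$. $\Box$

\medskip
Let $H^+$ be the set of real germs $f$ which extend holomorphically to a half-plane $\Re W^+>R$ and have an expansion $\sum h_\nu t^\nu\in H((t))$. This means that $f-\sum_{\nu\le N}h_\nu t^\nu=O(|t|^N)$ as $\Re W^+\to+\infty$, for every $N$. Related fields are constructed in \cite{spei2}.

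\begin{lemma}\label{pl}
An element of $H^+$ with zero expansion is zero, and $(H^+,W^+,\zeta)$ is a test field containing $H$.
\end{lemma}
{\bf Proof.}
If the expansion is zero, then on a fixed half-plane $\Re W^+\ge R$ the function $fe^{NW^+}$ is bounded for every $N$. The Phragm\'en--Lindel\"of principle gives $|f|\le Ce^{-N(\Re W^+-R)}$ with $C$ independent of $N$. So $f=0$.

By Lemma \ref{angle}, any other element is asymptotic to the first term of its expansion. Hence $H^+$ is a field, and its elements are $W^+$-regular and bounded by $e^{K\Re\zeta}$. It is closed under differentiation by Cauchy's estimates on unit discs, since $d\zeta/dW^+\to1$.

The valuation $\ord$ on $H^+$ has value group $\R$ and real closed residue field $H$. It is Henselian. Indeed, Newton's method lifts a simple root of a reduced polynomial to a holomorphic root, and (\ref{newton}), applied to the partial sums of the formal root, gives its expansion. Thus $H^+$ is real closed. $\Box$

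\subsection{Formal solutions}
We use a theorem of Cherlin and Dickmann \cite{cd}: real closed fields with a proper convex valuation ring eliminate quantifiers in the language of ordered rings with divisibility. For the ring of finite elements this says the following. In non-archimedean real closed fields, a first-order statement in $+,\cdot,<,\prec$ is decided by the type of finitely many integer polynomials in its parameters.

Let $\E=\kk((t))$, and let $\E\langle z\rangle$ be the Tate algebra of power series in $z=(z_1,\dots,z_n)$ whose coefficients tend to zero. It is Noetherian \cite[\S5.2]{bgr}. The next argument is that of Denef and van den Dries \cite{dd}.

\begin{lemma}\label{transfer}
Let $\hat\K\supset\E$ be a real closed field, complete for a real-valued valuation which extends $\ord$ and has a convex valuation ring. Let $F\subset\E\langle z\rangle$ be finite. A type which $F$ takes at a point of $\hat\K^n$ with finite coordinates is also taken at a point of $\E^n$ with finite coordinates.
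\end{lemma}
{\bf Proof.}
We use induction on $n$, the case $n=0$ being trivial. After a substitution $z_i\mapsto z_i+z_n^{c_i}$, $i<n$, the Weierstrass preparation theorem \cite[\S5.2]{bgr} writes each element of $F$ as $(1+u)Q$. Here $u$ has Gauss norm less than $1$, and $Q\in\E\langle z_1,\dots,z_{n-1}\rangle[z_n]$. The factors $1+u$ do not affect the type. For real $C$, the existence of $z_n\in[-C,C]$ at which the polynomials $Q$ have the given type is decided by the type of finitely many elements of $\E\langle z_1,\dots,z_{n-1}\rangle$. Apply the induction hypothesis to these elements. $\Box$

\section{Isolated solutions}\label{iso}
\begin{proposition}\label{isolated}
Consider finitely many equations, polynomial in the coordinates of $\R^n$ and in Dulac functions $G(T,p)$ whose arguments are among these coordinates. For each $G$ fix $T_1>T_0$ and a compact box $\Pi\subset P$. Then only finitely many isolated solutions satisfy all the conditions $T\ge T_1$, $p\in\Pi$.
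\end{proposition}
The proof occupies this section. Suppose that there is a sequence of distinct such solutions. Let $\sR$ be the ordered field of real sequences modulo a nonprincipal ultrafilter; functions and sets extend to it termwise. Our sequence is a point $a\in\sR^n$. A finite element of $\sR$ has a real limit, denoted by $\st$. We shall show that almost all terms of the sequence lie in one path component of the solution set, which is absurd.

\subsection{Scales and levels}
If $T(a)$ is finite, we treat $G$ as an analytic germ in the finite coordinates. For the other functions $G$, consider the numbers $T(a)$ and $p_i(a)T(a)$. By Gaussian elimination there are positive \emph{scales} $X_1\succ\dots\succ X_r\succ X_{r+1}=1$ such that each of these numbers is a real combination of $X_1,\dots,X_r$ plus a finite remainder. We adjoin $X_1,\dots,X_r$ and the remainders as new coordinates. For each $G$ we obtain relations
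\begin{equation}\label{rel}
T=\sum_{l=j}^rc_lX_l+\theta,\qquad p_iT=\sum_{l=j}^rc_{il}X_l+\theta_i,
\end{equation}
valid at $a$, where $c_j>0$, $c_{ij}=c_jp_i^0$ and $p^0=\st p(a)$. We call $X_j$ the scale of $G$.

A \emph{level} is a convex subring $\cO\supset\R$ of $\sR$. Let $\m$ be its maximal ideal, and write $\equiv$ for congruence modulo $\m$. At this level we keep only the set $I$ of coordinates with $a_i\in\cO$. A scale $X_j$ is \emph{absorbed} if $e^{X_j(a)}\in\cO$. The smallest scale which is not absorbed, if there is one, is the \emph{next scale} $X$.

Let $U_\eps\subset\R^I$ be the open set given by
\begin{itemize}
\item $|x_i-\st a_i|<\eps$ for the finite coordinates;
\item $\pm x_i>1/\eps$, with the sign of $a_i$, for the other coordinates;
\item $X_{j+1}<\eps X_j$ for the scales $X_j$ in $I$.
\end{itemize}
Let $\A$ be the ring of functions, each defined on some $U_\eps$, generated by
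\begin{itemize}
\item the coordinates in $I$, and the analytic germs at $\st a$ in the finite coordinates;
\item the functions $e^{cX_j}$, where $c\in\R$ and $X_j$ is absorbed;
\item the functions $G$ whose scale is absorbed, and all their derivatives.
\end{itemize}
It is closed under differentiation. Each $f\in\A$ is bounded by an element of $\cO$ on a ball of real radius about $a$. Let $\bar f$ be the class of $f(a)$ in the ordered field $\cO/\m$, and put $\p=\{f\in\A:\bar f=0\}$.

Choose $g=(g_1,\dots,g_m)$ in $\p$, with $m$ maximal such that some $m\times m$ Jacobian minor $J$ is not in $\p$. Write $x=(x',x'')$ with $J=\det\partial g/\partial x'$. Newton's method gives a unique point $b\equiv a$ with $g(b)=0$ and $b''=a''$.

Let $D_jf$ be the Jacobian of $(g,f)$ with respect to $(x',x''_j)$. The vector fields $D_j$ span the tangent spaces of the manifold $\{g=0,\ J\ne0\}$. The maximality of $m$ gives
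\begin{equation}\label{diffideal}
D_j\p\subset\p.
\end{equation}

A \emph{test curve} is an analytic germ $\gamma(s)$, $s\to+\infty$, which eventually lies in every $U_\eps$ and has the following properties:
\begin{itemize}
\item $\A\circ\gamma$ is contained in a test field $(H,W,Y)$;
\item $\p\circ\gamma=0$;
\item $X\circ\gamma\succ W$, if the next scale $X$ is in $I$.
\end{itemize}
For a finite set $F\subset\A$, let $Z(F,\eps)$ be the set of $x\in U_\eps$ at which every $f\in F$ has the sign of $\bar f$ (zero included). If $X$ is in $I$, we require in addition that
\begin{equation}\label{subexp}
\bigl|\log|f(x)|\bigr|<\eps X\qquad\text{for }f\in F\setminus\p.
\end{equation}

\begin{definition}
The level is \emph{good} if, for some choice of $g$, the following holds. For every finite $F\subset\A$ and every small $\eps$ there is a test curve $\gamma$ such that $F\circ\gamma$ has the type of $\bar F$, and $b$ is joined to $\gamma$ in $Z(F,\eps)$. The last condition means that one path component of $Z(F,\eps)$ contains the tail of $\gamma$ and almost all terms of $b$.
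\end{definition}
At a good level, all of $\p$ vanishes at $b$. The level of finite numbers is good: take $g=x-\st a$ and a constant curve.

\begin{lemma}\label{equal}
Let $\gamma$ be a test curve, and let $f\in\p$ be defined on $U_\eps$. Then $f$ vanishes on the component of $\{g=0,\ J\ne0\}\cap U_\eps$ which contains the tail of $\gamma$.
\end{lemma}
{\bf Proof.}
By (\ref{diffideal}), all iterated derivatives of $f$ along the $D_j$ vanish on $\gamma$ for large $s$. By analyticity they vanish on one and the same tail. So $f$ has zero Taylor series at a point of this connected analytic manifold. $\Box$

\medskip
Thus, to prove that a level is good, it suffices to find paths in $\{g=0,\ J\neq0\}$ which satisfy the \emph{inequalities} defining $Z(F,\eps)$.

\begin{lemma}\label{union}
The union $\cO$ of all good levels is good.
\end{lemma}
{\bf Proof.}
Levels are ordered by inclusion, so $\cO$ is a level. Choose $g,J,b$ for it, and let $F$ contain $g$ and $J$. Take a good level $\cO_1$ so large that it has the same coordinates and absorbed scales as $\cO$, and that $f(a)\notin\m_1$ for $f\in F\setminus\p$. The two levels then have the same ring $\A$, the same set $Z(F,\eps)$ and the same type of $\bar F$. Since $\p\subset\p_1$, a test curve for $\cO_1$ is a test curve for $\cO$.

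The points $b$ and $b_1$ lie on $\{g=0\}$ and are congruent to $a$ modulo $\m_1$. Newton's method, applied over the segment from $b''$ to $b_1''$, joins them in $\{g=0\}$ by points congruent to $a$ modulo $\m_1$. At such points all the inequalities hold. $\Box$

\subsection{The next level}
From now on $\cO$ is the largest good level. Let $\tau_0\in\m$ be the largest of the numbers
$$0,\qquad|a_i-b_i|\ \ (i\in I),\qquad|a_i|^{-1}\ \ (i\notin I),\qquad e^{-X(a)}.$$
If $\tau_0=0$, then $I$ contains all the coordinates, all scales are absorbed, and $b=a$. Taking for $F$ the original equations, we get the required contradiction.

Suppose that $\tau_0>0$. The numbers bounded by a power of $1/\tau_0$ form a level $\cO^+$ strictly larger than $\cO$. To finish the proof we show that $\cO^+$ is good. Its data are marked by $+$. There are two cases.
\begin{itemize}
\item[(E)] The scale $X$ is absorbed at the level $\cO^+$. Then $X$ is in $I$, since otherwise $X(a)\ge1/\tau_0$. No other new scale is absorbed. We put $\tau=e^{-X(b)}$.
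\item[(P)] No new scale is absorbed. We put $\tau=\tau_0$.
\end{itemize}
In both cases $\cO^+$ consists of the numbers bounded by a power of $1/\tau$. Define $x(u,t,z)\in\C^{I^+}$ by
$$x_i=u_i+t^cz_i\quad(i\in I),\qquad x_i=t^{-c'}z_i\quad(i\in I^+\setminus I).$$
The real numbers $c,c'>0$ are chosen so that $a=x(b,\tau,z^a)$ with $|z^a|<1/2$ in the maximum norm.

Let $\Omega_\eps$ be the set of complex pairs $(u,t)$, $t=e^{-\zeta}$, such that:
\begin{enumerate}
\item $|u_i-\st a_i|<\eps$ for the finite coordinates, $|X_{j+1}|<\eps|X_j|$ for the scales in $I$, and $u$ satisfies those relations (\ref{rel}) which involve only coordinates in $I$;
\item $\log|X_j|<\eps\Re X_j$ and $|\Re X_{j+1}|<\eps\Re X_j$ for the scales absorbed by $\cO^+$;
\item $\log(2+|u|)<\eps\Re\zeta$, and $\Re X_j<\eps\Re\zeta$ for the scales absorbed by $\cO$;
\item $\zeta=X$ in case (E).
\end{enumerate}
Here the scales are evaluated at $u$. The pair $(b,\tau)$ lies in every $\Omega_\eps$.

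Let $\tilde\A$ be obtained from $\A$ by inverting the real linear forms, in the scales from $I$ and the finite coordinates, which involve at least one scale. Each such form has modulus greater than $1$ on $U_\eps$ and on $\Omega_\eps$ when $\eps$ is small.

\begin{lemma}\label{approx}
Let $f\in\A^+$ and $N>0$. There is a finite sum $f^N=\sum f_\nu(u,z)t^\nu$, where the $f_\nu$ are polynomials in $z$ over $\tilde\A$, with the following property. For small $\eps$, for $(u,t)\in\Omega_\eps$ and for $|z|<2$, the function $f$ is holomorphic at $x(u,t,z)$, and
$$|f(x(u,t,z))-f^N|\le|t|^N,\qquad |f^N|\le|t|^{-C}.$$
\end{lemma}
{\bf Proof.}
It suffices to treat the generators, and the coordinates are trivial. Let $G$ have a scale $X_j$ absorbed by $\cO^+$. Conditions 1 and 2, with (\ref{rel}), give $\Re T=(c_j+O(\eps))\Re X_j$. They also show that $\log|T|$ and $\Re((p_i-p_i^0)T)$ are $O(\eps\Re T)$. Since
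$$|T||\Im p_i|\le|\Re((p_i-p_i^0)T)|+2|p_i-p_i^0|\Re T,$$
we get $(T,p)\in\mathbf D_{C\eps}(p^0)$. By condition 3 this persists when $u$ is displaced by $|t|^{c/2}$.

So every generator other than a new coordinate is holomorphic and $O(|t|^{-C})$ on the polydisc of radius $|t|^{c/2}$ about $u$. By Taylor's formula it remains to approximate its derivatives at $u$. For a generator of $\A$ these derivatives are already admissible coefficients.

In case (E), the exponentials of multiples of $X$ are powers of $t$, and a Dulac function of scale $X$ can be replaced by an elementary one. We are left with $e[u_0,\dots,u_k]$, where by (\ref{rel}) the $u_l$ are linear forms in the scales and the finite coordinates. If two of them have different scale parts, the last formula in (\ref{dd}) lowers $k$, with a denominator invertible in $\tilde\A$. Otherwise the first formula in (\ref{dd}) gives a power of $t$ times an element of $\A$. $\Box$

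\medskip
Evaluation at $b$ embeds the fraction field $k$ of $\A/\p$ into $\cO$. Let $\kk\subset\cO$ be its real closure, and let $\mathbb P\subset\cO^+$ be the real closure of $\kk(\tau^\nu:\nu\in\R)$. Let $\K$ be a maximal subfield of $\cO^+$ containing $\mathbb P$. It is real closed and maps isomorphically onto $\cO^+/\m^+$.

Let $\hat\K$ be the completion of $\K$ for the valuation $\ord y=\st(\log|y|/\log\tau)$. Identifying $t$ with $\tau$, we have $\mathbb P\subset\E=\kk((t))\subset\hat\K$. Let $z^\K$ be the point with coordinates in $\K$ which is congruent to $z^a$ modulo $\m^+$.

By Cauchy's estimates, the polynomials $f^N(b,\tau,z)$ converge as $N\to\infty$ to some $\hat f\in\E\langle z\rangle$. The map $f\mapsto\hat f$ is a ring homomorphism, compatible with differentiation. The value $\hat f(z^\K)$ represents the class of $f(a)$ modulo $\m^+$.

\subsection{The level $\cO^+$ is good}
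In this subsection $g$, $J$, $D_j$, the bar and the splitting $z=(z',z'')$ refer to $\cO^+$. Fix a finite set $F\subset\A^+$ and $\eps>0$. Add to $F$ the functions $1$ and $J$, the coordinates, the differences $x_i-\st a_i$, and the polynomials whose positivity defines $U^+_\eps$. By Lemma \ref{equal} we may then discard the elements of $\p^+$. Changing signs, we assume that $\bar f>0$ for all $f\in F$.

\medskip
\emph{Step 1. A semialgebraic tube.}
Choose $\mu>0$ such that $f(a)>\tau^{\mu-1}$ for $f\in F$, and such that $F$ and $g$ are bounded by $|t|^{-\mu}$ in the domain of Lemma \ref{approx}. Put $\omega=(\mu+2)/\eps$. Choose $N$ large, and then $\eps_1$ small. For real $(u,t)\in\Omega_{\eps_1}$, let $S(u,t)$ be the set of real $z$ with
$$|z|<1,\qquad|g^N|<2t^N,\qquad f^N>t^\mu\quad(f\in F).$$
If the next scale $X^+$ is in $I^+$, we add an inequality, linear in $z$, in two situations. In case (E) we require $X^+>\omega X(u)$. In case (P), if $X$ is not in $I$, we require $X>t^{-1/2}$. All these inequalities hold at $(b,\tau,z^a)$, with margins outside $\m^+$.

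Newton's method applies in the variables $z'$, with $K$ a power of $1/t$ which does not depend on $N$. It moves each $z\in S(u,t)$ by less than $t^{N/2}$, to a zero $\rho(u,t,z)$ of $g$ with the same $z''$. The map $\rho$ is continuous. At the corresponding point $x$ we have
\begin{equation}\label{ineq}
g(x)=0,\qquad t^\mu/2<f(x)\le t^{-\mu}\quad(f\in F).
\end{equation}
For $(b,\tau,z^a)$ this point is $b^+$.

\medskip
\emph{Step 2. A formal solution.}
The set $S(b,\tau)$ is open, semialgebraic and defined over $\mathbb P$. Its semialgebraic components are open, defined over $\mathbb P$, and semialgebraically path connected over any larger real closed field \cite{bcr}. Let $S_0$ be the component of $z^a$. Because of the margins, it contains $z^\K$.

The ideal of $\E\langle z\rangle$ generated by the $\hat f$, $f\in\p^+$, has finitely many generators, and they vanish at $z^\K$. Apply Lemma \ref{transfer} to these generators, to $\hat F$, and to polynomials describing $S_0$. We get a point $\hat z\in S_0$, with coordinates in $\E$, at which $\hat f=0$ for all $f\in\p^+$ and $\hat F$ has the type of $\bar F$.

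Since $\hat J(\hat z)\ne0$, the equations $\hat g=0$ define near $\hat z$ the graph of a power series, convergent on a small polydisc in $z''$. Let $f\in\p^+$. By (\ref{diffideal}), the restriction of $\hat f$ to this graph has zero Taylor series at $\hat z$. Hence it vanishes.

Let $z^0$ be a long partial sum of $\hat z$, and let $\tilde z$ be the point of the graph with the same component $z''$ as $z^0$. Then $z^0\in S_0$, $\ord(\tilde z-z^0)>N$, and
\begin{equation}\label{formal}
\hat f(\tilde z)=0\ \ \text{for all }f\in\p^+,\qquad\hat F(\tilde z)\ \text{has the type of }\bar F.
\end{equation}

Choose $w\in\kk$ and $d\in\A\setminus\p$ so that the ring $\mathcal B=(\tilde\A/\p)[1/d][w]$ contains the coefficients of $z^0$ and the inverse of the first coefficient of $\hat J(z^0)$. We also arrange that the monic minimal polynomial $Q$ of $w$ over $k$ has its coefficients in $(\A/\p)[1/d]$. The point $\tilde z$ is obtained from $z^0$ by Newton's iteration in $\E$, so all its coefficients lie in $\mathcal B$.

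\medskip
\emph{Step 3. The path.}
We now use that $\cO$ is good, for a large finite set $F_0\subset\A$ and a small $\eps_0$. Let $\gamma$ be the resulting test curve, with test field $(H,W,Y)$. Let $Z_0$ be the path component of $Z(F_0,\eps_0)$ which contains $b$ and the tail of $\gamma$.

By quantifier elimination, a suitable $F_0$ ensures the following. On $Z_0$ the function $d$ does not vanish, and $Q$ has simple roots and a constant number of real roots. So $w$, specified by its position among the real roots, is a continuous function on $Z_0$. Since $H$ is real closed and $\p\circ\gamma=0$, composition with $\gamma$ is a homomorphism $\mathcal B\to H$. Moreover, any prescribed finite list of elements of $\tilde\A[1/d][w]$ has the same signs on $Z_0$ as in $\kk$, and the same type on $\gamma$ as in $\kk$. We put in this list the first coefficients of the series $\hat f(\tilde z)$, $f\in F$, and the coefficients which occur in the next paragraph.

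Each inequality in the condition $z^0(u,t)\in S(u,t)$ has the form $\sum h_\nu(u)t^\nu>0$. The sum is finite, and the first coefficient which is nonzero in $\kk$ is positive. The earlier coefficients vanish on $Z_0$. Hence there is a positive $\sigma\in k$ such that these inequalities, and condition 3 for $\Omega_{\eps_1}$, hold whenever $u\in Z_0$ and $0<t<\sigma(u)$. This uses only finitely many further sign conditions, which we include in $F_0$. Conditions 1 and 2 hold if $F_0$ contains the relevant relations (\ref{rel}) and $\eps_0$ is small. If $X$ is in $I$, then (\ref{subexp}) gives $\sigma>e^{-X/\omega}$ on $Z_0$ for small $\eps_0$. We may assume that $\omega>1$.

Define a set $\mathcal Z$ of pairs $(u,t)$ with $u\in Z_0$, and an element $\zeta\in H$, by the table
$$
\begin{array}{lll}
\text{case (E):}&t=e^{-X(u)},&\zeta=X\circ\gamma;\\
\text{case (P), $X$ in $I$:}&e^{-X(u)/\omega}<t<\sigma(u),&\zeta=\sqrt{W\cdot X\circ\gamma};\\
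\text{otherwise:}&0<t<\sigma(u),&\zeta=W^2.
\end{array}
$$
In each case $\zeta\succ W$. The set $\mathcal Z$ is path connected. It contains $(b,\tau)$ and the tail of the curve $(\gamma,t)$, where $t=e^{-\zeta}$. Put
$$\gamma^+=x\bigl(\gamma,t,\rho(\gamma,t,z^0)\bigr).$$

Join $z^a$ to $z^0(b,\tau)$ by a semialgebraic path in $S_0$; termwise, this is a sequence of real paths. Then move $(u,t)$ in $\mathcal Z$ from $(b,\tau)$ to the curve, keeping $z=z^0(u,t)$. Applying $\rho$, we obtain a path from $b^+$ to $\gamma^+$ along which (\ref{ineq}) holds. In particular this path lies in $U_\eps^+$, and $J\neq0$ on it.

If $X^+$ is in $I^+$, the extra inequality of Step 1, or the second line of the table, gives $X^+>\omega\log(1/t)-1$ along the path. Together with (\ref{ineq}), this implies (\ref{subexp}) at the level $\cO^+$.

\medskip
\emph{Step 4. The curve $\gamma^+$ is a test curve.}
Form $W^+$ and $H^+$ as in Section \ref{one}. We claim that, as $\Re W^+\to+\infty$, the pair $(\gamma,t)$ eventually lies in every $\Omega_{\eps'}$. Condition 1 follows from the $W^+$-regularity of $H$. So does condition 2 for a scale absorbed by $\cO$, because $X_je^{-\eps'X_j}$ and $e^{\pm X_{j+1}-\eps'X_j}$ belong to $H$ and tend to $0$. Condition 3, and condition 2 for $X$ in case (E), follow from Lemma \ref{angle}. Thus Lemma \ref{approx} applies on half-planes.

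The functions $z^0$, $g^N(z^0)/t^N$ and $t^\mu/J^N(z^0)$ belong to $H^+$. By regularity, their bounds on the real axis persist on a half-plane, up to a factor $3/2$. So Newton's method applies there, and $z=\rho(\gamma,t,z^0)$ extends holomorphically.

Let $z^1$ be the partial sum of $\tilde z$ up to a large order $M$, with its coefficients composed with $\gamma$. It has the same component $z''$ as $z^0$, and it lies in the ball where (\ref{newton}) holds. Since $\hat g(\tilde z)=0$, Lemma \ref{approx} gives $g=O(|t|^{M-C})$ at $z^1$, with $C$ independent of $M$. By (\ref{newton}), $z-z^1=O(|t|^{M-C})$, with a larger $C$.

Consequently $f\circ\gamma^+\in H^+$ for every $f\in\A^+$, and its expansion is the image of $\hat f(\tilde z)$ under $\mathcal B\to H$. By (\ref{formal}) and Lemma \ref{pl}, we get $\p^+\circ\gamma^+=0$.

The type of $F\circ\gamma^+$ is determined by the first terms of the expansions, so it is the type of $\bar F$. In view of the functions added to $F$, the curve eventually lies in every $U^+_{\eps'}$. Finally, if $X^+$ is in $I^+$, then $X^+\circ\gamma^+\succ\zeta\sim W^+$. In case (E) this is part of the type. In case (P) it follows from the choice of $\zeta$, or from $X>t^{-1/2}$.

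So $\cO^+$ is good, contrary to the maximality of $\cO$. Proposition \ref{isolated} is proved. $\Box$

\section{O-minimality of the flow}\label{omin}
Let $\R_{\mathcal D}$ be the structure generated by the semialgebraic sets and by the restrictions of all Dulac functions to sets $[T_1,\infty)\times\Pi$ as in Proposition \ref{isolated}. It contains the exponential and all bounded globally subanalytic sets.

\begin{theorem}\label{ominimal}
The structure $\R_{\mathcal D}$ is o-minimal.
\end{theorem}
{\bf Proof.}
Substitute $T=T_1+s^2$, and parametrize each side of $\Pi$ by an affine image of $2u/(1+u^2)$. This turns the generators into analytic functions on whole Euclidean spaces. By Wilkie's theorem of the complement \cite{wilk}, an expansion of the real ordered field by such smooth functions is o-minimal if, in each family defined without quantifiers, the number of connected components of the fibers is bounded.

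Consider the rings generated by the coordinates, by the functions $1/(1+x_i^2)$, and by the generators above with coordinates as arguments. They are closed under differentiation. After adding variables, Proposition \ref{isolated} applies to systems of equations from these rings. A set defined without quantifiers is a projection of the zero set of one of their elements. The required bound is now an instance of a theorem of Lion \cite{lion}, and we recall the argument.

We first show, by induction on $d$, that a square system $f(\lambda,x)=0$, $\lambda\in\R^d$, has a bounded number of nondegenerate solutions $x$. The case $d=0$ is Proposition \ref{isolated}. Adding the equation $x_0\det\partial_xf=1$, we may assume that all solutions are nondegenerate. Write $\lambda=(\lambda',\lambda_d)$. For fixed $\lambda'$ the solutions $(\lambda_d,x)$ form a closed one-dimensional submanifold, and $\lambda_d$ is strictly monotone on each of its components. So it suffices to bound the number of these components.

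Each component contains a critical point of the squared distance to a given point. By the theorems of Sard and Fubini, this point can be fixed so that the critical points are nondegenerate for almost every $\lambda'$. They are then nondegenerate solutions of the Lagrange system, which has $d-1$ parameters. This gives a bound for a dense set of $\lambda$, and hence for all $\lambda$ by the implicit function theorem.

Now suppose that a zero set $\{x:f(\lambda,x)=0\}$ has at least $l$ components. Choose $\rho$ so that they all meet the ball $|x|<\rho$. For small $\eta>0$, the compact set $\{f^2+\eta|x|^2\le\eta\rho^2\}$ has at least $l$ components containing points where the inequality is strict. Therefore, for small generic $c$, the function $f^2+\eta|x|^2+\langle c,x\rangle$ has at least $l$ nondegenerate critical points. The previous bound, with parameters $(\lambda,\eta,c)$, bounds $l$. $\Box$

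\begin{theorem}\label{flow}
Let $v_0$ have a hyperbolic singular point, and let $B$ be a small closed ball about it. Let $\Lambda$ be the set of those $\lambda$ in a small closed ball for which the singular point of $v_\lambda$ in $B$ has real eigenvalues. Then the local flow
$$\{(\lambda,T,x,\phi_\lambda^T(x)):\ \lambda\in\Lambda,\ T\ge0,\ \phi^s_\lambda(x)\in B\text{ for }0\le s\le T\}$$
is definable in $\R_{\mathcal D}$. If $v_0$ has a non-real eigenvalue, its local flow is not definable in any o-minimal structure.
\end{theorem}
{\bf Proof.}
The local stable and unstable manifolds are analytic and depend analytically on $\lambda$. Straighten them, choose linear coordinates adapted to Lyapunov functions, and rescale. The family takes the form (\ref{saddle}), with parameter $\lambda$, and satisfies (\ref{diss}).

For $\lambda\in\Lambda$ write $A_0(\lambda)=O_1\Delta_1O_1^{-1}$ and $B_0(\lambda)=O_2\Delta_2O_2^{-1}$, with $O_i$ orthogonal and $\Delta_i$ real upper triangular. The tuples $p=(\lambda,O_1,\Delta_1,O_2,\Delta_2)$ obtained in this way form a compact subanalytic set $\Sigma$. Let the entries of $p$ vary independently near $\Sigma$. Replace $A$ by $A-A_0(\lambda)+O_1\Delta_1O_1^{-1}$, and modify $B$ in the same way. The new family satisfies all the assumptions of Section \ref{dulac}, and on $\Sigma$ it is the old one.

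By (\ref{diss}) and Lemma \ref{cont}, the orbit segments in $\{|x|,|y|\le1/2\}$ are exactly those given by $\mathcal D$ with $|\xi|,|\eta|\le1/2$. Cover the compact set of data $(p,\xi,\eta)$ by finitely many boxes. Theorem \ref{isdulac} then gives definability for $T\ge T_1>0$. For $T\le T_1$, with $T_1$ small, the flow is a restricted analytic map. The condition that all intermediate points lie in $B$ is definable as well.

Conversely, suppose that the local flow of $v_0$ is definable. Then so is its differential $T\mapsto e^{TM}$ at the singular point. Take a real invariant plane of $M$ belonging to a non-real eigenvalue. The times at which $e^{TM}$ acts on this plane as a scalar form an infinite discrete definable set. $\Box$

\medskip
A planar saddle has real eigenvalues for all small $\lambda$. So the Dulac maps of planar saddles, with their dependence on parameters, are all definable in $\R_{\mathcal D}$.

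\section{Cyclicity of hyperbolic polycycles}\label{cycsec}
A periodic orbit is called isolated if it is an isolated fixed point of its Poincar\'e map. The next theorem applies in particular to every hyperbolic polycycle $\Gamma$.

\begin{theorem}\label{cyc}
Let $\Gamma\subset\R^n$ be a compact set on which all singular points of $v_0$ are hyperbolic. Let $\Lambda$ be the set of small $\lambda$ for which the corresponding singular points of $v_\lambda$ have real eigenvalues. There is a neighborhood $U$ of $\Gamma$ such that, for every $\ell$, the number of isolated periodic orbits of $v_\lambda$ contained in $U$ and of length at most $\ell$ is bounded uniformly in $\lambda\in\Lambda$.
\end{theorem}
If the eigenvalues of $v_0$ are real and simple, then $\Lambda$ is a full neighborhood of $0$. By (\ref{diss}), one passage near a singular point has bounded length. So orbits making a bounded number of turns near a polycycle have bounded length, although their periods are unbounded.

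\medskip\noindent
{\bf Proof.}
Take balls $B_i$ of radius $2d$ about the singular points, as in Theorem \ref{flow}. Take a bounded semialgebraic neighborhood $U$ of $\Gamma$ whose closure contains no other singular point of $v_0$. Fix a small $T_1>0$. Call an orbit segment \emph{simple} if it lies in one of the $B_i$, or if it starts in $\overline U$ and lasts at most $T_1$. Let $\mathcal R_k$ be the set of $(\lambda,T,x,\phi^T_\lambda(x))$, $\lambda\in\Lambda$, realized by a chain of at most $k$ simple segments. This set is definable by Theorem \ref{flow}.

Follow an orbit in $U$. From a point within distance $d$ of the center of some $B_i$, go on until the boundary of $B_i$. From any other point, where the speed is bounded below, go on for the time $T_1$. The simple segments so obtained have lengths bounded below. Hence every orbit segment in $U$ of length at most $\ell$ is a chain of at most $k=k(\ell)$ simple segments.

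An isolated periodic orbit $\gamma\subset U$, of length at most $\ell$ and period $T$, now gives a connected component $\gamma\times\{T\}$ of the set $\{(x,T):(\lambda,T,x,x)\in\mathcal R_k\}$. These sets form a definable family. By Theorem \ref{ominimal}, the number of their components is bounded. $\Box$

\begin{corollary}
Let $n=2$, and let $\Gamma$ be a polycycle with any number of hyperbolic saddles. For a suitable neighborhood $U$ of $\Gamma$, the set of pairs $(\lambda,x)$ such that $\lambda$ is small and $x$ lies on a limit cycle of $v_\lambda$ contained in $U$ is definable in $\R_{\mathcal D}$. A neighborhood of $\lambda=0$ splits into finitely many definable cells, on each of which the number of these limit cycles is finite and constant.
\end{corollary}
{\bf Proof.}
Cover $\overline U$ by finitely many flow boxes and saddle boxes. A closed planar orbit meets a transversal segment at most once. So it passes through each box at most twice, and its length is bounded. Thus one relation $\mathcal R_k$ describes all closed orbits in $U$. Being contained in $U$, being isolated, and lying on the same closed orbit are then definable conditions. Apply Theorem \ref{cyc} and cell decomposition. $\Box$

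\section{Concluding remarks}
For $n\ge3$ none of the hypotheses of Theorem \ref{cyc} can simply be dropped. A Shilnikov loop of a saddle-focus \cite{sh65} is approached by infinitely many hyperbolic periodic orbits making one turn, so the eigenvalues have to be real. Multiplying this field by the squared distance to the singular point makes all the eigenvalues zero and keeps the orbits, so hyperbolicity is needed too. A suspended horseshoe shows that the length has to be bounded.

The proof of Theorem \ref{cyc} works in a finite atlas of a compact analytic manifold. The gradient of an analytic Morse function, for any analytic metric, has real eigenvalues. Its orbits have bounded length by the \L ojasiewicz inequality. Its whole flow is therefore given by one relation $\mathcal R_k$, and is definable in $\R_{\mathcal D}$. Nicolaescu \cite{nico} obtained such tameness for gradients which are analytically linearizable at the critical points.

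Our bounds are not effective. We also do not prove Roussarie's conjecture, or Speissegger's, at non-hyperbolic singular points. At a saddle-node, the coefficients of the expansion in the largest exponential scale carry a Stokes phenomenon. They are not real functions of a lower level in the sense of Section \ref{iso}, and Lemma \ref{approx} is not available.

\end{document}
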